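# Tracy–Widom Fluctuations in the Moderate Deviations of Howitt–Warren Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quenched probability that a random motion in a Howitt–Warren flow travels a distance $x$ in time $t$. For every characteristic measure, its logarithm has GUE Tracy–Widom fluctuations on the scale $x^{4/3}/t$ throughout the range $t^{3/4}(\log t)^{C}\le x\le t(\log t)^{-C}$. The same holds for nearest-neighbour random walks in any nondegenerate i.i.d. space-time environment. As a consequence we obtain Tracy–Widom fluctuations for the rightmost of many sticky Brownian motions. The main step is an approximate Burke property, which requires no exact solvability and whose relative error does not accumulate with time.

*AMS subject classification.* 60K35, 60K37, 60F05.

## 1 Introduction

### 1.1 Overview

A Howitt–Warren flow is a family of random transition kernels on $\mathbb R$ whose averaged $n$-point motions are sticky Brownian motions [LR, HW]. These flows are scaling limits of random walks in i.i.d. space-time environments [SSS]. At diffusive distances their fluctuations belong to the Edwards–Wilkinson class. Yu [Yu] proved this for the dual smoothing process, following the work of Balázs, Rassoul-Agha and Seppäläinen [BRS] on the random average process.

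Farther out, Kardar–Parisi–Zhang behaviour is expected. Barraquand and Corwin [BC] found Tracy–Widom fluctuations at ballistic distances for the exactly solvable Beta environment, and Barraquand and Rychnovsky [BR] did so for the flow with uniform characteristic measure. The crossover was predicted to occur at distance $t^{3/4}$ [LT, BL]. Das, Drillick and Parekh [DDP1, DDP2] proved convergence to the KPZ equation at that distance for general flows and environments. They state in [DDP1] the expectation that the Tracy–Widom law appears whenever $x\gg t^{3/4}$. To our knowledge, published results of this kind outside the solvable cases concern environments that change with time [OPR] or directions that approach the axis [GRSZ].

We prove the prediction for every Howitt–Warren flow in the whole moderate deviation regime, up to logarithmic factors at its two ends.

### 1.2 Howitt–Warren flows

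Let $(K_{s,t})_{s\le t}$ be the flow with drift $0$ and finite nonzero characteristic measure $\nu$ on $[0,1]$, and put $|\nu|=\nu([0,1])$. We normalize as in [SSS], so that $|X^1_t-X^2_t|-4|\nu|\int_0^t1_{\{X^1_s=X^2_s\}}ds$ is a martingale for the 2-point motion. With $C_0$ a large absolute constant, we consider $t\to\infty$ and
$$t^{3/4}(\log t)^{C_0}\le x\le t(\log t)^{-C_0}.\tag{1.1}$$
Write $\mathrm{TW}$ for the GUE Tracy–Widom law.

**Theorem 1.1.** *For every $\nu$ there are deterministic convex functions $I_t$ such that, along any sequence satisfying (1.1),*
$$\frac{\log K_{0,t}(0,[x,\infty))+tI_t(x/t)}{\tfrac12|\nu|^{-2/3}\,x^{4/3}/t}\ \Longrightarrow\ \mathrm{TW}.$$
*For $v=x/t$ in this range, $I_t(v)\sim v^2/2$ and $I_t'(v)\sim v$.*

**Corollary 1.2.** *Let $X^1,\dots,X^n$ be the $n$-point motion started at $0$. Suppose that $t^{1/2}(\log t)^{3C_0}\le\log n\le t(\log t)^{-3C_0}$, and define $x\sim\sqrt{2t\log n}$ by $tI_t(x/t)=\log n$. Then*
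$$2|\nu|^{2/3}x^{-1/3}\Big(\max_{i\le n}X^i_t-x\Big)\Longrightarrow\mathrm{TW}.$$

### 1.3 Discrete flows

Let $(\omega_{n,y})$ be i.i.d. in $[0,1]$. Given $\omega$, a walk $S$ at $y\in\mathbb Z$ at time $n$ moves to $y+1$ with probability $\omega_{n,y}$ and otherwise stays. Put
$$p=\mathbb E\omega,\qquad \sigma^2=p(1-p),\qquad \gamma=\mathbb E[\omega(1-\omega)]/\sigma^2 .$$
We measure space in units $1/\gamma$ and time in units $1/\gamma^2$, setting $X_{n\gamma^2}=\gamma(S_n-np)$. From now on $K_{s,t}$ is the quenched kernel of $X$, and $E^\omega$ is the quenched expectation.

**Theorem 1.3.** *Fix $p\in(0,1)$ and $\gamma_0<1$. Take any sequence of environment laws with mean $p$ and $0<\gamma\le\gamma_0$, and any $t,x$ satisfying (1.1). Then*
$$\frac{\log K_{0,t}(0,[x,\infty))+tI_t(x/t)}{\big((1-\gamma)^2x^4/(2\sigma^6t^3)\big)^{1/3}}\ \Longrightarrow\ \mathrm{TW}.$$
*Here $I_t$ is the convex function defined in Section 2.1. It satisfies $I_t(v)\sim v^2/(2\sigma^2)$ and $I_t'(v)\sim v/\sigma^2$ in this range.*

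**Remark 1.4.** Every fixed law that is neither deterministic nor carried by $\{0,1\}$ is covered, with no ellipticity assumption. The uniformity as $\gamma\to0$ yields Theorem 1.1. We do not treat fixed velocities or the logarithmic windows omitted by (1.1).

The proof has three steps.

1. We insert an empty site along a competition interface. This gives an exact identity, from which we deduce that the logarithm of the smoothing process with exponential data stays close to a random walk in a convex order.
2. We deduce the exponents $1/3$ and $2/3$ and the curvature of the free energy by induction on scales.
3. We replace slabs of the flow by slabs of the directed landscape.

Several ingredients come from earlier work. Competition interfaces go back to Ferrari and Pimentel [FP], and the first step is related in spirit to the integration by parts of Gu and Quastel [GQ]. The comparison of nearby slopes in the second step follows [CG, BCS]. The cubic exponent in (5.3) is a form of the identity of Rains and of Emrah, Janjigian and Seppäläinen [EJS]. Lindeberg replacement of landscape slabs is due to Dauvergne and Zhang [DZ]. Quastel and Sarkar [QS] compared dynamics through a common invariant measure.

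Section 2 contains preliminaries. Sections 3, 4 and 5 carry out the three steps, and Section 6 proves the theorems.

## 2 Preliminaries

### 2.1 The smoothing process with exponential data

Put
$$N=t^4,\qquad L=(\log N)^2,\qquad \lambda=x/(\sigma^2t),\qquad \delta=\lambda^{1/25},\qquad \kappa=\delta^{1/10}.$$
We take $C_0$ so large that $\lambda^{-1}$ and $\lambda^4t$ exceed any of the fixed powers of $L$ required below. Constants $c,C$ depend only on $p$ and $\gamma_0$ unless stated otherwise.

A quantity is *negligible* if it is $O(e^{-cL})$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Polynomially many such events may be intersected. Times and positions are rounded to the lattice without comment.

The averaged kernel over time $r$ is denoted $\bar K_r$. Define $\Lambda_a$ by $\bar K_re^{\theta\cdot}(0)=e^{r\Lambda_a(\theta)}$. Then $\Lambda_a''=\sigma^2+O(\lambda)$ on $[0,4\lambda]$.

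Let $W(y)=y+w(y)$ be a two-sided walk on the lattice, independent of $\omega$ and pinned near the origin. Its increments are Gamma distributed with mean $\gamma$ and second moment $\gamma$. Thus $w$ is centered, with variance $1-\gamma$ per unit length. For $r\le N$ define
$$B_r=K_{-r,0}\,e^{\theta W},\qquad h_r=\log B_r,\qquad m_r(\theta)=\mathbb Eh_r(y)-\theta y,\qquad \Lambda=m_N/N .$$
The function $B_r$ is increasing, $h_r$ has stationary increments, and $m_r$ is smooth and convex. We set $I_t(v)=\sup_{0\le\theta\le1}(\theta v-\Lambda(\theta))$. Below, $\theta\in[\lambda/4,4\lambda]$.

Two walks cannot cross without meeting. Hence quenched bridges with ordered endpoints can be coupled in order, and $K_{s,t}$ is totally positive of order two.

Put $\nabla B(y)=B(y+\gamma)-B(y)$. A one-step computation shows that the masses $\nabla B_r(y)$ are transported by a reflected copy of the flow, the dual flow. In particular, with $T(y,z)=K_{0,t}(y,[z,\infty))$,
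$$(T(0,x+y))_y\overset d=(T(-y,x))_y .\tag{2.1}$$

Exponential martingales give, for $0<a\le1$,
$$\mathbb P\Big(\sup_u\big(|w(u)-w(0)|-a|u|\big)>z/a\Big)\le4e^{-cz}.\tag{2.2}$$
So w.o.p., for $|y|\le N^5$ and all $y'$,
$$\theta|w(y')-w(y)|\le C\lambda^{1/3}(1+\lambda|y'-y|).\tag{2.3}$$
Jensen's inequality gives, for $|k|\le20$,
$$\mathbb Ee^{kh_r(0)}\le e^N,\qquad \mathbb Ee^{k(h_r(y')-h_r(y))}\le e^{N+|y'-y|}.\tag{2.4}$$
By monotonicity, w.o.p. for $|y|\le N^5$ and all $y'$,
$$|h_r(y')-h_r(y)|\le N+|y'-y|.\tag{2.5}$$
We use these crude bounds to discard negligible events inside expectations, and displacements larger than $N^2$.

### 2.2 The 2-point motion

Let $D$ be the difference of two walks in the same environment, under the averaged law. Let $\mathcal T_r$ be its time at $0$ up to time $r$, and put $q_r(y)=P(D_r=0\mid D_0=y)$.

**Lemma 2.1.** *For $r\ge1$, $Ee^{c\mathcal T_r/\sqrt r}\le2$ and $q_r(0)\le C/\sqrt r$. For every $r$, there are $c_u\ge0$ with*
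$$q_r(y)=\sum_{u\in\gamma\mathbb Z_+}c_u1_{\{|y|\le u\}},\qquad \sum_uc_u(2u+1)=1 .$$

*Proof.* The chain $D$ jumps by $\pm\gamma$ with probability $\sigma^2$ each away from $0$, and $\gamma\sigma^2$ each at $0$. Thus $|D_r|-2\sigma^2\mathcal T_r$ is a martingale, and $E\mathcal T_r\le C\sqrt r$ from every starting point. Khasminskii's lemma gives the exponential moment.

The chain is lazy, and reversible for the measure giving mass $1$ to $0$ and $\gamma$ to every other site. Hence $q_r(0)$ decreases in $r$, which gives its bound. Since $|D|$ is stochastically monotone, $q_r(y)$ decreases in $|y|$. Finally, invariance of the measure gives $q_r(0)+\gamma\sum_{y\ne0}q_r(y)=1$. ∎

**Lemma 2.2.** *Let $1\le r\le N$, and let $f$ be bounded by $f_0$ with Lipschitz constant $f_1$.*

(i) *W.o.p., $|K_{0,r}f(0)-\bar K_rf(0)|\le Lr^{1/4}f_1$.*

(ii) *If $\lambda^2\sqrt r\le c$, then $Y(f)=e^{-r\Lambda_a(\theta)}K_{0,r}(fe^{\theta\cdot})(0)$ has variance at most $C\sqrt r(\lambda f_0+f_1)^2$.*

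*Proof.* Reveal the environment one time step at a time. In (i) the martingale increments are $\sum_yK_{0,s}(0,y)(\omega_y-p)\nabla\bar K_{r-s-\gamma^2}f$. Their Hoeffding variance proxies sum to at most $f_1^2E^\omega\mathcal T_r$. By Jensen's inequality and Lemma 2.1, $E^\omega\mathcal T_r\le L\sqrt r$ w.o.p., and (i) follows.

In (ii) the same decomposition bounds the variance by
$$C(\lambda f_0+f_1)^2\,\tilde E\big[\mathcal T_re^{C\lambda^2\mathcal T_r}\big].$$
Here $\tilde E$ refers to the pair chain with exponentially tilted steps. The exponential appears because a step taken together has normalized weight $1+O(\lambda^2\gamma^2)$. The difference of this pair is a walk of the same type with comparable parameters, so the proof of Lemma 2.1 applies. ∎

### 2.3 Regularity of the slope

**Proposition 2.3.** *For each $r\le N$, w.o.p. for all $|y|,|y'|\le3N^4$,*
$$|h_r(y')-h_r(y)-\theta(y'-y)|\le\delta(1+\lambda|y'-y|),\tag{2.6}$$
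$$|h_r(y)-\theta W(y)-r\Lambda_a(\theta)|\le\delta^2(1+\lambda^2r).\tag{2.7}$$

*Proof.* Cut $[0,r]$ at times $0=r_0<r_1<\cdots$ into blocks of length $\lambda^{-2}L^{-2}$, the first possibly shorter. Assume (2.3), and (2.5) at these times. W.o.p. every block kernel $K$ has the following two properties for $|y|\le4N^4$.

- The sums $\sum_{|u|>1/\lambda}K(y,y+u)e^{5\lambda|u|}$ and $\sum_{|u|>N^2}K(y,y+u)e^{N+|u|}$ are negligible.
- If the block has length $s\ge1/\lambda$, the distribution functions of $K(y,\cdot)$ and $\bar K_s(y,\cdot)$ differ by at most $CLs^{-1/8}$.

The first follows from Markov's inequality. The second is Lemma 2.2(i) applied to ramps of width $s^{3/8}$. In both, monotonicity reduces the union bound to a unit grid.

We prove the assertions at the times $r_j$ by induction, shortening the window by $2N^2$ at each step. They hold at $r_0$ by (2.3). If (2.6) holds at $r_{j-1}$, then, since $B_{r_{j-1}}$ is monotone,
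$$B_{r_j}=(1+O(\lambda^{1/10}))\,\bar K_{r_j-r_{j-1}}B_{r_{j-1}}.$$
For a first block shorter than $1/\lambda$, this follows instead from (2.3), because the displacement is at most $L\lambda^{-1/2}$ up to negligible tails. Iterating, with $\delta_0=\lambda^{1/24}$ and $s=r_j-r_i$,
$$|h_{r_j}-\log\bar K_sB_{r_i}|\le\delta_0^2(1+\lambda^2s).\tag{2.8}$$
Taking $i=0$ and using (2.3) gives (2.7), with $C\delta_0^2$ in place of $\delta^2$. Therefore the difference quotients of $h=h_{r_j}$ over lengths $u\ge\max(\delta_0L/\lambda,\delta_0\lambda r_j)$ are $\theta+O(\delta_0\lambda)$.

For $\delta_0L/\lambda\le u\le\delta_0\lambda r_j$, choose $i$ so that $s$ is comparable to $u/(\delta_0\lambda)$. Displacements larger than $C\lambda s$ contribute a negligible fraction of $\bar K_sB_{r_i}$. For smaller displacements $z$, the binomial law satisfies
$$\bar K_s(z)^2\le e^{Cu^2/s}\bar K_s(z+u)\bar K_s(z-u).$$
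Cauchy–Schwarz and (2.8) now give
$$h(y+u)+h(y-u)-2h(y)\ge-C(u^2/s+\delta_0^2\lambda^2s)\ge-C\delta_0\lambda u .$$
Thus a right difference quotient over length $u$ exceeds the one over length $2u$ by at most $C\delta_0\lambda$. The opposite inequality holds for left quotients. Summing over dyadic lengths, all quotients with $u\ge\delta_0L/\lambda$ are $\theta+O(\delta_0\lambda\log N)$. Monotonicity handles shorter lengths, and (2.6) follows. ∎

By (2.7) and convexity, $|\Lambda-\Lambda_a|\le C\delta^2\lambda^2$ and $|\Lambda'(\theta)-\sigma^2\theta|\le C\delta\lambda$ on $[\lambda/2,2\lambda]$. This gives the asymptotics of $I_t$ stated in Theorem 1.3.

## 3 An approximate Burke property

**Proposition 3.1.** *Let $\theta\in[\lambda/2,2\lambda]$ and $r\le N$. Let $\alpha$ be any finite nonzero measure on the lattice points of $[-N^2,N^2]$. Up to negligible additive errors,*
$$\mathbb E\log\langle\alpha,e^{\theta W-\kappa\theta w}\rangle\le\mathbb E\log\langle\alpha,B_r\rangle-m_r\le\mathbb E\log\langle\alpha,e^{\theta W+\kappa\theta w}\rangle .$$

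### 3.1 Inserting a vacancy

A *split* of $\alpha$ at $z$ is a decomposition $\alpha=\alpha^-+\alpha^+$, with $\alpha^-$ carried by $(-\infty,z]$ and $\alpha^+$ by $[z,\infty)$. Write $a^\pm=\alpha^\pm(\{z\})$, and let $S$ shift a measure one site to the right. Let $\xi$ be an independent copy of one increment of $\theta W$, and put $\xi^\pm=\xi\pm\kappa(\xi-\theta\gamma)$.

With $\Phi_r(\alpha)=\mathbb E\log\langle\alpha,B_r\rangle$, define
$$V_r=\Phi_r(\alpha^-+S\alpha^+)-\Phi_r(\alpha),\qquad U_r^\pm=\mathbb E\Phi_r(\alpha^-+e^{\xi^\pm}\alpha^+)-\Phi_r(\alpha).$$
Monotonicity of $B_r$ gives $0\le V_r\le\theta\gamma$, and clearly $|U_r^\pm|\le C\gamma$. At $r=0$ the increments of $h_0$ are i.i.d., so $V_0$ equals the expression $U_0$ formed with $\xi$. By convexity,
$$U_0^-\le V_0\le U_0^+.\tag{3.1}$$

We let the split evolve in two moves.

1. Give the whole atom at $z$ to $\alpha^\pm$ with probability $a^\pm/(a^-+a^+)$. If the atom is zero, do nothing.
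2. Apply one step of the environment to both parts.

After the first move the supports are disjoint, so the second move produces a new split. The total measure simply follows the flow.

Because the supports are disjoint and the environment is i.i.d., the second move commutes in law with shifting $\alpha^+$. It also commutes with multiplying $\alpha^+$ by a constant. The first move changes $\langle\alpha^-+S\alpha^+,B\rangle$ by $-a^+\nabla B(z)$ or by $a^-\nabla B(z)$, and this change has mean zero. The same is true of $\langle\alpha^-+e^{\xi^\pm}\alpha^+,B\rangle$, with $(e^{\xi^\pm}-1)B(z)$ in place of $\nabla B(z)$.

Let $G^V_j\ge0$ and $G_j^\pm\ge0$ be the resulting Jensen gaps of the logarithm, evaluated at $B=B_j$ and the current split. We obtain the exact identities
$$V_r=\mathbb EV_0+\sum_{0<j\le r}\mathbb EG_j^V,\qquad U_r^\pm=\mathbb EU_0^\pm+\sum_{0<j\le r}\mathbb EG^\pm_j.\tag{3.2}$$
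Here $j$ runs over lattice times. The split at time $-j$ is independent of $B_j$. The identities also hold on any subinterval of time, conditionally on $B_{j'}$ for a $j'$ below that subinterval.

Taylor's formula gives
$$G^V=\frac{a^-a^+(\nabla B(z))^2}{2\langle\alpha^-+S\alpha^+,B\rangle^2}\Big(\frac{B(z+\gamma)}{B(z)}\Big)^{\vartheta}\quad\text{for some }|\vartheta|\le2.\tag{3.3}$$
After averaging over $\xi$, it also gives
$$G^\pm=\frac{a^-a^+B(z)^2}{2\langle\alpha,B\rangle^2}\,\theta^2\gamma\,\big(1\pm2\kappa(1-\gamma)+O(\kappa^2)\big).\tag{3.4}$$

### 3.2 Comparison of the gaps

Put $\ell_1=\delta^{1/2}/\lambda$, $\ell_2=\delta^{1/4}/\lambda$ and $\ell_3=\delta^{1/8}/\lambda$. For an interval $I$ let
$$Q(I,u)=\sum_{y\in I}\sum_{|y'-y|\le u}\nabla B(y)\nabla B(y').$$
Suppose that $B$ satisfies (2.6), that $I$ has length comparable to $\ell_3$, and that $I$ lies within $3\ell_3$ of $z$. Then for $\ell_1\le u\le\ell_3$,
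$$Q(I,u)=(1+O(\delta^{1/8}))\,\theta^2B(z)^2|I|(2u+1).\tag{3.5}$$

For $B=B_0$, w.o.p. (3.5) holds also for all $u<\ell_1$. Indeed, the corresponding quadratic form in the increments of $W$ has mean $|I|(2u+1)$. Cut $I$ into blocks of length $\ell_1$. Their contributions are 2-dependent, and w.o.p. at most $CL^2\ell_1(1+u)$. Hoeffding's inequality then gives relative error $CL^3(\ell_1/\ell_3)^{1/2}\le\delta^{1/8}$. Monotonicity in $I$ and $u$ leaves only polynomially many cases.

Call $B_j$ *$k$-good* if (2.5) holds for $|y|\le kN^4$, if (2.6) holds on $[-kN^4,kN^4]$, and, when $j=0$, if this extension of (3.5) holds there. Each $B_j$ is 3-good w.o.p.

Call a split *tame* if $\alpha$ is a probability measure, $\langle\alpha,e^{10|\cdot|}\rangle\le e^{N^3}$, and $|z|\le N^4/4$.

**Lemma 3.2.** *Let $0\le j-j'\le2\ell_2^2$, with either $j'=0$ or $j-j'\ge\ell_2^2$. For every tame split,*
$$\mathbb E[G_j^V;B_{j'}\text{ is 2-good}]\le\mathbb EG_j^+,\qquad \mathbb EG^V_j\ge\mathbb E[G_j^-;B_{j'}\text{ is 1-good}].$$

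*Proof.* Condition on a 1-good $B=B_{j'}$. In time $j-j'$, displacements exceed $L\ell_2$ only with negligible probability. So, conditionally w.o.p.,
$$B_j(y+i)=(1+O(\delta^{1/8}))B(y)\qquad\text{for }|y|\le N^4/2,\ |i|\le2\ell_3.$$
By tameness and (2.5), the part of $\alpha$ outside this window is negligible in all pairings.

Let $I=[z,z+\ell_3)$. The conditional mean of $\sum_{y\in I}(\nabla B_j(y))^2$ is the sum of $\nabla B(y)\nabla B(y')$ times the probability that dual walks from $y,y'$ end at a common site of $I$. Up to negligible terms, it lies between the values of $\sum_uc_uQ(I',u)$ for $I'$ equal to $I$ shortened or lengthened by $L\ell_2$ at each end. Here the $c_u$ come from Lemma 2.1 at time $j-j'$.

The terms with $u>\ell_3$ are negligible. If $j'\neq0$, the terms with $u<\ell_1$ have relative size at most $C\ell_1q_{j-j'}(0)\le C\delta^{1/4}$. Therefore (3.5) gives
$$\mathbb E\Big[\sum_{y\in I}(\nabla B_j(y))^2\,\Big|\,B\Big]=(1+O(\delta^{1/9}))\,\theta^2\ell_3B(z)^2 .$$

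Let $\bar G$ be the average of $G^V$ over the translates $B_j(\cdot+i)$, for lattice points $i\in[0,\ell_3)$. By (3.3),
$$\mathbb E[\bar G\mid B]=(1+O(\delta^{1/9}))\,\frac{a^-a^+B(z)^2}{2\langle\alpha,B\rangle^2}\,\theta^2\gamma.$$
To discard the exceptional event here, note that monotonicity gives
$$\bar G\le\frac{C\gamma a^-a^+B_j(z+\ell_3+1)^4}{B_j(z)^2\langle\alpha,B_j\rangle^2}.$$
By Jensen's inequality, the ratios $B_j(y)/B(y)$ in the window and $\langle\alpha,B_j\rangle/\langle\alpha,B\rangle$ have bounded conditional moments of the positive and negative orders needed. So Cauchy–Schwarz applies.

Since $\delta^{1/9}\ll\kappa$, comparison with (3.4) gives
$$\mathbb E[G^-_j\mid B]\le\mathbb E[\bar G\mid B]\le\mathbb E[G_j^+\mid B].$$
The gap $G^V$ depends only on the increments of $h_j$, and the increments of $(h_j,h_{j'})$ are jointly stationary. If one of the translates of $B_{j'}$ is 2-good, then $B_{j'}$ is 1-good. Both assertions follow. ∎

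### 3.3 Proof of Proposition 3.1

Normalize $\alpha$ to have mass one. We first show that, for every split of $\alpha$,
$$U_r^--\gamma\cdot\text{negligible}\le V_r\le U_r^++\gamma\cdot\text{negligible}.\tag{3.6}$$
Stop the evolution when the split ceases to be tame. Divide time into blocks of length $\ell_2^2$. For $j$ in the $i$-th block, take $j'=(i-2)_+\ell_2^2$. By (3.1), (3.2) and Lemma 3.2, only two kinds of terms remain to be bounded.

*Gaps for which $B_{j'}$ is not good.* Apply (3.2) to one block, conditionally on $B_{j'}$. The gaps $G^-$ in the block sum to at most $C\gamma$. The gaps $G^V$ sum to at most the conditional mean of $F(\gamma)-F(0)$, where $F(i)=\log\langle\alpha,B(\cdot+i)\rangle$ is evaluated at the start of the block. Averaging over translations in $[0,1)$,
$$\mathbb E[F(\gamma)-F(0);\text{not 2-good}]\le C\gamma\,\mathbb E[F(2)-F(0);\text{not 3-good}].$$
By tameness and (2.4), this is $\gamma$ times a negligible quantity. There are at most $N$ blocks.

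*Gaps after stopping.* Their conditional sum is $V-\mathbb EV_0$ or $U^--\mathbb EU_0^-$, and hence at most $C\gamma$. By Doob's inequality, the moment condition in tameness fails with probability at most $e^{-N^3/2}$.

Otherwise we stop because $|z|>N^4/4$. If $z>0$, use $V_0,U_0^-\ge0$ and $\log(1+u)\le u$. Averaging over translations as above, both sums are at most
$$C\gamma\,\mathbb E\big[\langle\alpha^+,B(\cdot+2)\rangle/\langle\alpha,B\rangle\big].$$
If $z<0$, use instead $V_0,U_0^-\ge\theta\gamma\,\mathbb E\pi$, where $\pi=\langle\alpha^+,B\rangle/\langle\alpha,B\rangle$. The evolution preserves the mean of $\pi$, so both sums are at most $C\gamma\,\mathbb E(1-\pi)$. In either case the expectation is negligible, by the moment condition and (2.4). This proves (3.6).

Now write $\alpha=\alpha^-+S\alpha^+$, with $\alpha^-$ the mass at the leftmost site. By (3.6), we may replace the shift $S$ by a factor $e^{\xi^+}$ for an upper bound, or $e^{\xi^-}$ for a lower bound. This shortens the support by one site. After at most $2N^2/\gamma$ such steps, a single atom remains. Its mass is the pairing of $\alpha$ with the exponential of a walk having increments $\xi^\pm$. This is the assertion. ∎

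Take $\alpha$ with two atoms, and let $\Delta=h_r(y+\ell)-h_r(y)-\theta\ell$ with $0<\ell\le N^2$. Proposition 3.1 bounds $\mathbb E\log(1+e^{\pm\Delta-u/2})$. Bernstein's inequality then gives, for $u\ge1$,
$$\mathbb P(|\Delta|>u)\le Ce^{-cu}+Ce^{-cu^2/(\lambda^2\ell)}+\text{negligible}.\tag{3.7}$$

## 4 Fluctuation bounds and curvature

Let $\mu^\theta_r$ be the *polymer measure*: the quenched law of a path of duration $r$ from $0$, reweighted by $e^{\theta W(X_r)}$. The scales of height, distance and slope are
$$H_r=\max\{L,(\lambda^4r)^{1/3}\},\qquad R_r=\sqrt{rH_r},\qquad d_r=\sqrt{H_r/r}.$$
Note that $\lambda^2R_r\le H_r^2$.

From (2.3), (2.7) and Doob's inequality for the tilted averaged walk,
$$\mathbb E\mu_r^\theta\Big(\max_{u\le r}|X_u-\sigma^2\theta u|>C(\delta\lambda r+\sqrt{Lr})\Big)\ \text{is negligible}.\tag{4.1}$$

### 4.1 From curvature to tail bounds

Given a smooth convex function $\Gamma$, put $J_r(\theta)=h_r(0)-\theta w(r\Gamma'(\theta))$. Its mean is $m_r(\theta)$. We say that $\Gamma$ *fits up to time $s\le t$* on an interval of slopes in $[\lambda/2,2\lambda]$ if the following hold on that interval:

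- $|\Gamma'(\theta)-\sigma^2\theta|\le C\delta\lambda$ and $|\Gamma'(\theta')-\Gamma'(\theta)|\le|\theta'-\theta|+d_s$;
- for $1\le r\le s$, the mean or a median of $J_r(\theta)$ is within $H_r$ of $r\Gamma(\theta)$.

Each use of the following lemmas shortens the interval by $O(\delta\lambda\log N)$. There are $O(\log N)$ uses, so the total loss is $o(\lambda)$.

**Lemma 4.1.** *If $\Gamma$ fits up to time $s$, then for $1\le r\le s$ and $\rho\ge1$,*
$$\mathbb E\mu^\theta_r\Big(\max_{u\le r}|X_u-u\Gamma'(\theta)|>\rho R_r\Big)+\mathbb P\big(|J_r-r\Gamma(\theta)|>\rho H_r\big)\le Ce^{-c\sqrt\rho}+\text{negligible}.$$

*Proof.* Let $p(\rho)$ be the supremum of the first term over $r$ and $\theta$. Suppose that $p(\rho)\le e^{-\sqrt\rho}+e_0$ for $\rho\ge\rho_0$, with $e_0$ negligible. By (4.1) this holds with $\rho_0=N$. We show that $\rho_0$ can be replaced by $C\rho_0^{1/3}$. Write $v=\Gamma'(\theta)$.

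*Heights.* Let $u\ge C\rho_0^{2/3}$ and $R=\min(u^{3/2}R_r,N)$. Restrict the paths to a tube of radius $R$ around the line of slope $v$. This changes $J_r$ by at most $1$, except with probability $2p(u^{3/2})$ plus a negligible term.

The restricted variable is independent of its spatial translate by $3R$. The unrestricted $J_r$ and its translate differ by an increment of $h_r-\theta y$ and an increment of $\theta w$, both over length $3R$. By (3.7) and symmetrization,
$$\mathbb P(|J_r-\operatorname{med}J_r|>uH_r)\le Ce^{-c\sqrt u}+Ce_0+\text{negligible}.$$
So the mean and the median differ by $O(\rho_0^{2/3}H_r)$. Since $\Gamma$ fits, the same tail bound holds around $r\Gamma(\theta)$.

*Endpoints.* Let $\rho\ge C\rho_0^{1/3}$, $y=rv+\rho R_r$ and $d=\rho d_r/4$. By (4.1), we may assume $d\le C\delta\lambda$. Since $W$ increases,
$$\log\mu^\theta_r(X_r>y)\le h_r^{\theta+d}(0)-h_r^\theta(0)-dW(y),$$
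where the superscript records the slope. With $v'=\Gamma'(\theta+d)$ we have $r(v'-v)\le\rho R_r/2$. The right side is the sum of three kinds of terms:

- the deterministic term $r(\Gamma(\theta+d)-\Gamma(\theta))-dy\le-\rho^2H_r/8$;
- the fluctuations of $J_r(\theta+d)$ and $J_r(\theta)$ around $r\Gamma(\theta+d)$ and $r\Gamma(\theta)$;
- the term $\theta(w(rv')-w(rv))+d(w(rv')-w(y))$, which has order $\sqrt\rho H_r$.

Hence $\mathbb E\mu^\theta_r(X_r>y)\le Ce^{-c\rho}+Ce_0+\text{negligible}$. The left tail is treated in the same way, with $\theta-d$.

*Paths.* Measure positions from the line of slope $v$. Let $e_r(D)$ and $p_r(D)$ be the averaged probabilities that the endpoint, respectively the path, deviates by more than $D$. By monotone coupling, the midpoint exceeds $2D$ with averaged probability at most $e_r(D)+e_{r/2}(D)$.

On each half of the time interval, start an auxiliary polymer of duration $r/2$ at $3D$. If it ends above $2D$ while the original path is below $2D$ at both ends of that half, the two bridges can be ordered. Thus
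$$p_r(30D)\le Ce_r(D)+Ce_{r/2}(D)+2p_{r/2}(27D).$$
Here we apply the inequality to one-sided deviations and add the two sides at the end. We have $R_{r/2}\le R_r/\sqrt2$ and $0.9\sqrt2>1$. Iterate until the duration is so short that (4.1) applies. This gives
$$p(\rho)\le Ce^{-c\rho}+CN(e_0+\text{negligible})\qquad\text{for }\rho\ge C\rho_0^{1/3}.$$

After $O(\log\log N)$ repetitions, $\rho_0$ is bounded and the additive error is still negligible. The bound on heights follows from the first step. ∎

**Lemma 4.2.** *If $\Gamma$ fits up to time $s$, then for $r\le s$ and $n\le N-r$,*
$$|m_{n+r}-m_n-m_r|\le C\kappa H_r,\qquad |m_r-r\Lambda|\le C\kappa H_r .$$

*Proof.* For $r\le1$, argue as below with (2.7) in place of Lemma 4.1. Let $\alpha$ be a copy of $K_{0,r}(0,\cdot)$ independent of $W$, and let
$$F(a)=\mathbb E\log\langle\alpha,e^{\theta W+a\theta w}\rangle.$$
Then $F(0)=m_r$. By Proposition 3.1, $m_{n+r}-m_n$ lies between $F(-\kappa)$ and $F(\kappa)$, up to negligible errors. Since $F$ is convex, it suffices to show that $F(1)-F(0)\le CH_r$.

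Put $d=\min(d_r,\delta\lambda)$ and $y_0=r\Gamma'(\theta)$. By (2.2),
$$\theta|w(y)-w(y_0)|\le Z+d|W(y)-W(y_0)|\quad\text{for all }y,\qquad \mathbb EZ\le C\lambda^2/d\le CH_r.$$
Therefore
$$F(1)-F(0)\le CH_r+\sum_\pm\mathbb E\big|h_r^{\theta\pm d}(0)-h^\theta_r(0)\mp dW(y_0)\big|.$$
The decomposition used for endpoints in Lemma 4.1 bounds the last sum by $CH_r$.

For the second assertion, cut $[0,N]$ into pieces of length $r$. The remainder contributes $O(r^2/N)\le\kappa$. ∎

### 4.2 Changing the slope in a window

Suppose that $\Lambda$ fits up to time $r$ and $H_r=(\lambda^4r)^{1/3}$. Put $v=\Lambda'(\theta)$, and consider the window $rv+[-\rho R_r,\rho R_r]$. Let $\mathcal R_{\theta'}$ be the likelihood ratio that turns the increments of $\theta W$ in this window into those of $\theta'W$. This is a change of the Gamma scale parameter. For $|\theta'-\theta|\le Cd_r$,
$$\|\mathcal R_{\theta'}\|_2\le\exp\big(C\rho(\theta'-\theta)^2/d_r^2\big).$$

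**Lemma 4.3.** *For such $\theta'$,*
$$\mathbb E[(J_r(\theta)-r\Lambda(\theta))\mathcal R_{\theta'}]=m_r(\theta')-r\Lambda(\theta)-(\theta'-\theta)rv+O\big(\|\mathcal R_{\theta'}\|_2H_r(e^{-c\sqrt\rho}+\text{negligible})\big).$$

*Proof.* If the increments were changed on the whole line, the formula would hold without error. Couple the two versions so that they agree in the window. Their values differ by the logarithm of the ratio of the two polymer masses of the window.

By Lemma 4.1 and Cauchy–Schwarz, both averaged exit probabilities are at most $C\|\mathcal R_{\theta'}\|_2(e^{-c\sqrt\rho}+\text{negligible})$. Both variables have second moments at most $C\|\mathcal R_{\theta'}\|_2H_r^2$. If both exit masses are below $1/2$, bound the logarithm by twice their sum. Otherwise use Cauchy–Schwarz. ∎

### 4.3 Induction on scales

**Proposition 4.4.** *On $[3\lambda/4,3\lambda/2]$, the function $\Lambda$ fits up to time $t$, and*
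$$\Lambda'(\theta')-\Lambda'(\theta)=\sigma^2(\theta'-\theta)+o(|\theta'-\theta|+d_t).$$

*Proof.* Write $\mathcal C(\eta,d)$ for the bound
$$|\Lambda'(\theta')-\Lambda'(\theta)-\sigma^2(\theta'-\theta)|\le\eta|\theta'-\theta|+d.$$
We use the following elementary fact. If $\Lambda$ is convex, $|\Lambda-g|\le e$ and $|g''|\le b$, then $|\Lambda'-g'|\le C\sqrt{be}$ away from the ends of the interval.

*The first scale.* Let $s_0=\kappa^{1/4}\lambda^{-4}$ and $r\le s_0$. By (2.2) with $a=r^{-1/4}$, w.o.p.
$$\theta|w(y)-w(r\Lambda_a')|\le C\kappa^{1/16}(L+|y-r\Lambda'_a|/\sqrt r).$$
Moreover, $\operatorname{Var}Y(1)\le C\kappa^{1/8}$ by Lemma 2.2(ii). So $J_r-r\Lambda_a\to0$ in probability, and $\Lambda_a$ fits up to time $s_0$.

Now $m_{s_0}''=\mathbb E\operatorname{Var}_{\mu^\theta_{s_0}}W(X_{s_0})$. By Lemma 4.1, we may truncate at $|X_{s_0}-s_0\Lambda_a'|\le L^3\sqrt{s_0}$. On this range $\theta w$ is constant up to $L^C\kappa^{1/16}$. Apply Lemma 2.2(ii) and Chebyshev's inequality to the truncated first and second powers of $(X_{s_0}-s_0\Lambda_a')/\sqrt{s_0}$. This gives
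$$m_{s_0}''/s_0=\sigma^2+O(\kappa^{1/50}).$$
Lemma 4.2 gives $|\Lambda-m_{s_0}/s_0|\le CL\kappa^{3/4}\lambda^4$. Hence $\mathcal C(C\kappa^{1/50},\kappa^{1/3}\lambda^2)$ holds.

Let $s_1=L^3\lambda^{-4}$, so that $d_{s_1}=\lambda^2/L$. Cutting time into pieces of length $s_0$, Lemma 4.2 gives $|m_r-r\Lambda|\le C(s_1/s_0)\kappa L\le L$ for $r\le s_1$. Thus $\Lambda$ fits up to time $s_1$, and $\mathcal C(C\kappa^{1/50},\kappa^{1/4}d_{s_1})$ holds.

*The inductive step.* Suppose that $s\ge s_1$, that $\Lambda$ fits up to time $s$, and that $\mathcal C(\eta,\kappa^{1/4}d_s)$ holds. Apply Lemma 4.3 with $r=s$ and $\rho=L^3$.

For $|\theta'-\theta|\le d_s/L^2$, the $k$-th derivative of $\mathcal R_{\theta'}$ has $L^2$ norm at most $C(L^2/d_s)^k$, for $k\le3$. Also $\|J_s-s\Lambda\|_2\le CH_s=Csd_s^2$. So on this interval $m_s/s$ agrees, up to a negligible error, with a function $g$ such that
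$$|g''|\le L^C,\qquad |g'''|\le L^C/d_s.$$
Lemma 4.2 gives $|\Lambda-g|\le C\kappa d_s^2$. Hence $|\Lambda'-g'|\le L^C\kappa^{1/2}d_s$ on the middle half of the interval.

Comparing difference quotients of $\Lambda'$ and $g'$ with step $\kappa^{1/8}d_s$, we find $|g''-\sigma^2|\le\eta+L^C\kappa^{1/8}$ on the middle quarter. Chaining such intervals yields
$$\mathcal C(\eta+\kappa^{1/10},\,L^C\kappa^{1/2}d_s).$$

Let $s'=\min(\kappa^{-3/8}s,t)$. Then $L^C\kappa^{1/2}d_s\le\kappa^{1/4}d_{s'}$. For $r\le s'$, Lemma 4.2 gives $|m_r-r\Lambda|\le C\kappa^{5/8}H_s$. So $\Lambda$ fits up to time $s'$.

At most $\log N$ steps reach $t$, and $\kappa^{1/10}\log N\to0$. ∎

## 5 Comparison with the directed landscape

### 5.1 Admissible pairs

From now on Brownian motions are two-sided, with variance $2$ per unit length. Let $\mathcal L$ be the directed landscape [DOV], and put
$$\mathcal L_sf(y)=\max_z\,[f(z)+\mathcal L(z,0;y,s)].$$
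This is the KPZ fixed point [MQR, NQR]. We use the following known facts.

- The variable $\mathcal L(0,0;0,1)$ has law TW, and $\mathcal L$ is invariant under $1{:}2{:}3$ scaling and shears [DOV].
- On compact sets, $\mathcal L$ and its geodesics are limits of Brownian last passage percolation [DOV].
- The function $\mathcal L(z,0;y,s)+(z-y)^2/s$ is bounded by $s^{1/3}$ times logarithmic factors times a random constant. Geodesics obey a corresponding $2/3$-Hölder bound. Both constants have stretched exponential tails, with exponents $3/2$ and $3$ [DOV, Corollary 10.7, Proposition 12.3].
- Rescaled TASEP converges to the KPZ fixed point when the initial data converge. Brownian motion is invariant modulo height shifts. The law of $\max(\mathcal L_sf+g)$ is symmetric in $f$ and $g$ [MQR].

For a Brownian motion $A$, we have $(A,\mathcal L_sA)\overset d=(-\mathcal L_sA,-A)$ modulo a common additive constant. Indeed, this holds for the height function of stationary TASEP at density $1/2$ by time reversal, and it passes to the limit. Combined with the symmetry in $f,g$, it gives an identity of processes. For independent $F$, $A$ and $\mathcal L$,
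$$\mathcal L_sA+\max(F-A)\ \overset d=\ A+\max(\mathcal L_sF-A).\tag{5.1}$$

**Definition 5.1.** A pair $(A,\tilde A)$ of random continuous functions, considered modulo a common additive constant, is *admissible* if the following hold for all $\rho\ge1$. Here $J=\tilde A(0)-A(0)$.

1. The pair is stationary, and both components have Brownian increments.
2. $P(|J|>\rho)\le Ce^{-\rho^{1/5}}$.
3. Normalize $A(0)=0$. The joint law of $(A|_{(-\infty,0]},\tilde A|_{(-\infty,-\rho]})$ and $(A|_{[0,\infty)},\tilde A|_{[\rho,\infty)})$ is within $Ce^{-\rho^{1/5}}$ of the product of its marginals, in total variation.
4. For real $|z|\le\rho^{-9/20}$,
$$E\big[Je^{z(A(\rho)-A(-\rho))-2\rho z^2}\big]=z^2+O(e^{-\rho^{1/5}}).\tag{5.2}$$

The pair $(A,\mathcal L_1A)$ is admissible. Properties 1 and 2 follow from the facts above.

For property 3, last passage values restricted to opposite sides of a line are independent before taking the limit. By the ordering of geodesics, the restriction has no effect unless the maximizing path to $\rho$ or to $-\rho$ crosses that line.

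For property 4, $EJ=0$, because the mean height at time $s$ is proportional both to $s$ and to $s^{1/3}$. The weight in (5.2) gives $A$ drift $2z$ in the window. By shear invariance, drift $2z$ on the whole line raises the mean by $z^2$. Now localize as in Lemma 4.3.

### 5.2 Admissible pairs between two barriers

Let $\rho$ be large. In this subsection *small* means $O(\exp(-c\rho^{1/10}))$.

**Lemma 5.2.** *For $y\ge2\rho$, the law of*
$$\big((\tilde A-A(0))|_{[2\rho,y]},\ (A-A(0))|_{[y+2\rho,\infty)}\big)$$
*is the same for all admissible pairs, up to a small error in total variation.*

*Proof.* Let $z_0=\rho^{-9/20}$. Write $\approx$ for equality up to $O(\exp(-c\rho^{1/5}))$, uniformly for imaginary $|z|\le z_0/2$. Factors $e^{C\rho|z|^2}$ are absorbed by this error.

The difference between the two main terms of (5.2) is entire in $z$, and bounded by $Ce^{C\rho^{1/10}}$ on $|z|\le z_0$. By the two-constants theorem, (5.2) holds with $\approx$ for our imaginary $z$.

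Let $\zeta=\tilde A(\rho)-A(0)$ and $\zeta'=A(0)-\tilde A(-\rho)$, and put $\varphi(z)=Ee^{z\zeta}$. Let $Z$ be a function of the increments of $\tilde A$ on $[\rho,\infty)$, with $|Z|\le1$. The sum $\zeta+\zeta'$ is Gaussian and independent of $Z$. So property 3 gives
$$E[e^{z\zeta}Z]\,Ee^{z\zeta'}\approx e^{2\rho z^2}EZ .$$
Taking $Z=1$ shows that both characteristic functions have modulus at least $\frac12e^{-2\rho|z|^2}$. Hence $E[e^{z\zeta}Z]\approx\varphi(z)EZ$. This relation may be differentiated in $z$, because second derivatives are $O(\rho)$.

We compute $E[\zeta e^{z(\tilde A(3\rho)-A(0))}]$ in two ways. By the last relation, it is $\approx\varphi'(z)e^{2\rho z^2}$. By property 3 applied at $2\rho$, and then (5.2) applied at $\rho$, it is
$$\approx\varphi(z)\,E[\zeta e^{z(A(2\rho)-A(0))}]\approx\varphi(z)\,e^{2\rho z^2}(2\rho z+z^2).$$
Solving the differential equation,
$$\varphi(z)\approx\exp(\rho z^2+z^3/3).\tag{5.3}$$

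Write $\tilde A(2\rho)-A(0)=(A(\rho)-A(0))+(\tilde A(2\rho)-A(\rho))$. By property 3, the first summand may be taken to be a Gaussian independent of the second summand and of later increments. It makes the frequencies $|z|>z_0/2$ contribute a small amount. Apply Fourier inversion, with values in signed measures, and use the tail bound for $|\tilde A(2\rho)-A(0)|>\rho$. We conclude that $\tilde A(2\rho)-A(0)$ has a universal law and is independent of the later increments of $\tilde A$, up to small errors.

Finally, let $Z$ be a function of $(\tilde A-A(0))|_{[2\rho,y]}$ with $|Z|\le1$. By property 3 at $y+\rho$ and the independence just proved,
$$E[Ze^{z(A(y+\rho)-\tilde A(y))}]\,\varphi(z)\approx E[Ze^{z(\tilde A(y+2\rho)-\tilde A(y))}]=e^{2\rho z^2}EZ+\text{small}.$$
In the last equality the error may be taken to be $\approx0$ by using the Fourier form of that independence, which is $E[e^{z\zeta}Z]\approx\varphi(z)EZ$. To do so, work with the joint Fourier transform in $\tilde A(2\rho)-A(0)$ and $A(y+2\rho)-\tilde A(y)$, both frequencies being at most $z_0/2$.

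The increment $A(y+2\rho)-A(y+\rho)$ is again an independent Gaussian, and the later increments of $A$ are independent as well. Fourier inversion in these two variables completes the proof. ∎

**Lemma 5.3.** *Put $\eta=\rho^{2/3}$. Let $F,U$ be deterministic barriers, equal to $-\infty$ and $+\infty$ respectively outside $[-\rho^{100},\rho^{100}]$. Suppose that*
$$U(y)-F(y')\ge5\eta\quad\text{whenever }|y-y'|\le20\rho.$$
*For any prescribed value of $A(-2\rho^{100})$, the probability $P(A\ge F,\ \tilde A\le U)$ is the same for all admissible pairs, up to a small error.*

*Proof.* Let $\Omega_0$ be the event that, on $[-3\rho^{100},3\rho^{100}]$, any two values of $A$ or $\tilde A$ at points within distance $30\rho$ differ by at most $\eta$. Its complement has small probability. Let $F^*$ and $U_*$ be the supremum of $F$ and the infimum of $U$ within distance $10\rho$.

Explore from left to right along a grid of spacing $2\rho$, starting with $A$. At a grid point $y$, proceed as follows.

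- If we are observing $A$ and $A(y)\ge U_*(y)-2\eta$, skip the next interval and resume with $\tilde A$. Otherwise observe $A$ on the next interval and check that $A\ge F$.
- If we are observing $\tilde A$ and $\tilde A(y)\le F^*(y)+2\eta$, skip the next interval and resume with $A$. Otherwise observe $\tilde A$ on the next interval and check that $\tilde A\le U$.

On $\Omega_0$, a decision that leaves us observing $A$ guarantees $\tilde A\le U$ on $[y,y+10\rho]$. A decision that leaves us observing $\tilde A$ guarantees $A\ge F$ there. Hence, on $\Omega_0$, the event $\{A\ge F,\tilde A\le U\}$ occurs exactly when all checks pass.

At a switch from $A$ to $\tilde A$ at $y$, the past observations involve only $A$ up to $y$ and $\tilde A$ up to $y-2\rho$. By property 3, they are independent of the subsequent observations relative to $A(y)$, up to a small error. For each position of the next switch, Lemma 5.2 gives the law of the observations until the following switch from $A$ to $\tilde A$.

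Induct over these cycles. The errors add, and the number of cycles and of pairs of switching points is polynomial in $\rho$. So the law of all observations is universal up to a small error. ∎

### 5.3 Replacing one slab

An *$\varepsilon$-pair* is an admissible pair with heights multiplied by $\varepsilon^{1/3}$ and distances by $\varepsilon^{2/3}$. Put $a=1/100$ and $\rho=\varepsilon^{-a}$.

**Proposition 5.4.** *Let $\phi\in C_c^2(\mathbb R)$. Let $b$ equal $-\infty$ outside a finite subset of $[-\rho,\rho]$. Let $F$ be a random upper semicontinuous function, independent of the pairs. Suppose that the maximizer of $F-A$ has density at most $C_F$ and lies outside $[-\rho,\rho]$ with probability at most $C_F\varepsilon^{10}$. Then*
$$E\phi\big(\max(\tilde A+b)+\max(F-A)\big)$$
*is the same for all $\varepsilon$-pairs, up to $C(\phi,C_F)\,\varepsilon^{5/4}$.*

*Proof.* Restrict $F$ to $[-\rho,\rho]$, and let $u$ denote the argument of $\phi$. Put $\ell=\rho\varepsilon^{2/3}$ and $\eta=\rho^{2/3}\varepsilon^{1/3}$. Small errors are $O(\varepsilon^k)$ for every $k$. We have
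$$\phi(u)=\int\phi''(r)(r-u)_+dr,\qquad (r-u)_+=\int1\{A+c\ge F,\ \tilde A+c\le r-b\}\,dc .$$

Condition on $F$. If $\max b+\max F<-3/\varepsilon$, both expectations are small. Otherwise we may restrict $c$ to an interval of length $O(1/\varepsilon)$, with small error. Let
$$g=\max\{b(y)+F(y'):|y-y'|\le20\ell\}.$$
For $r\ge g+5\eta$, Lemma 5.3 applies. On $\Omega_0$ we have $u\ge g-\eta$. So the remaining values of $r$ contribute at most $C\eta^2P(u\le g+5\eta)$, plus a small error.

Take a grid $(y_i)$ of spacing $\ell$ in $[-\rho,\rho]$. Let $b_i,F_i$ be the maxima of $b,F$ within $21\ell$ of $y_i$. On $\Omega_0\cap\{u\le g+5\eta\}$, both of the following events occur for some $i$:
$$E_i=\{A-A(y_i)+b\le b_i+10\eta\},\qquad E_i'=\{F-A+A(y_i)\le F_i+10\eta\}.$$
The first is decreasing in $A-A(y_i)$ and the second is increasing. Harris's inequality gives $P(E_i\cap E_i')\le P(E_i)P(E_i')$.

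Raise $A$ by $12\eta$ within $21\ell$ of $y_i$, interpolating linearly to $0$ at distance $2\eta^2$. This shift has bounded Cameron–Martin norm. On $E_i\cap\Omega_0$, it moves the maximizer of $A+b$ to within $2\eta^2$ of $y_i$. Hölder's inequality gives
$$P(E_i)\le C\,P\big(|\operatorname{argmax}(A+b)-y_i|\le2\eta^2\big)^{1-a}+\text{small}.$$
Therefore $\sum_iP(E_i)\le C(\eta^2/\ell)(\rho/\ell)^a$.

The same argument, averaged over $F$, gives $P(E_i')\le C\eta^{2(1-a)}$. The total contribution is at most
$$C\eta^{4-2a}(\eta^2/\ell)(\rho/\ell)^a\le C\varepsilon^{5/4}.\qquad∎$$

## 6 Proofs of the main results

### 6.1 Rescaled slabs

Choose $\theta\sim\lambda$ with $t\Lambda'(\theta)=x$. Then $tI_t(x/t)=\theta x-t\Lambda(\theta)$. Put
$$\chi=\theta^2(1-\gamma),\qquad H=(\sigma^2\chi^2t/2)^{1/3},\qquad R=2H^2/\chi .$$
The quantity $H$ is asymptotic to the denominator in Theorem 1.3. Also $H\gg L^2$ and $R^2=2\sigma^2tH$.

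For $0\le a\le b\le1$, define
$$\mathcal Q_{a,b}f(y)=\frac1H\log E^\omega\Big[e^{\theta(X_{bt}-X_{at})-(b-a)t\Lambda(\theta)+Hf((X_{bt}-bx)/R)}\,\Big|\,X_{at}=ax+Ry\Big].$$
These operators satisfy $\mathcal Q_{a,c}=\mathcal Q_{a,b}\mathcal Q_{b,c}$. They are monotone and commute with adding constants.

Let $A^t(y)=\theta(w(bx+Ry)-w(bx))/H$. This process converges to Brownian motion. By (2.2), $\sup_y(|A^t(y)|-|y|)$ is tight.

**Lemma 6.1.** *For fixed $b-a=\varepsilon$, the pairs $(A^t,\mathcal Q_{a,b}A^t)$ are tight, locally uniformly. Every limit is an $\varepsilon$-pair, with constants independent of $\varepsilon$.*

*Proof.* Proposition 4.4 allows us to use Lemmas 4.1–4.3 up to time $t$. Chaining with (3.7) controls increments down to length $L^2/\lambda^2$. Below that length, (3.7) and monotonicity bound the oscillation of the height by $O(L^2)=o(H)$. Together with Lemma 4.1, this gives tightness and property 2.

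Let $\tilde A$ be a limit of $\mathcal Q_{a,b}A^t$. Proposition 3.1 with finitely many atoms shows that
$$E\max_i\big(c_i+\tilde A(y_i)-\tilde A(y_0)\big)$$
has its Brownian value for all $(c_i)$. Differentiating in $c_0$ identifies the joint distribution function of the increments. This gives property 1.

For property 3, restrict paths to one side of the line through $0$ of slope $x/t$. The two restricted families are independent. By monotone coupling and Lemma 4.1, except with probability $Ce^{-c\sqrt\rho}+o(1)$, the restriction changes all relevant rescaled heights by at most $(\log2)/H$.

Property 4 is the limit of Lemma 4.3. The likelihood ratio converges to the exponential in (5.2), and is bounded in every $L^k$. By Lemma 4.2 and Proposition 4.4, the rescaled mean converges to $z^2$. ∎

**Proposition 6.2.** *The pair $(A^t,\mathcal Q_{0,1}A^t(0))$ converges in law to $(A,\mathcal L_1A(0))$.*

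*Proof.* Let $f$ be finite on a finite set and $-\infty$ elsewhere. Let $F_0$ be $f$ translated by an independent uniform variable in $[0,\beta]$. For $\varepsilon=1/M$, put $F_k=\mathcal L_{k\varepsilon}F_0$, independently of everything else.

The maximizer of $F_k-A$ has density at most $1/\beta$, by translation invariance. It satisfies the tail condition of Proposition 5.4, by the parabolic bound on $\mathcal L$. Define
$$\Psi_k^t=E\phi\big(\mathcal Q_{0,1-k\varepsilon}A^t(0)+\max(F_k-A^t)\big),\qquad 0\le k\le M.$$

In $\Psi^t_k$ and $\Psi^t_{k+1}$, restrict the rescaled position at time $(1-(k+1)\varepsilon)t$ to $[-\rho,\rho]$. By Lemma 4.1, this costs $O(\varepsilon^{10})+o(1)$.

Divide this window into cells of length $1/H$. The restricted operator $\mathcal Q_{0,1-(k+1)\varepsilon}$, evaluated at $0$, acts on a tight family of functions $g$ as $\max(g+b)+o(1)$. Here $b$ is $H^{-1}$ times the logarithm of the weights of the cells. It is independent of the next slab, and the error is uniform in $b$.

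Pass to a subsequence as in Lemma 6.1. Up to these errors, $\Psi_k^t$ is the expectation in Proposition 5.4 for the limiting pair, with $F=F_k$. By (5.1), $\Psi_{k+1}^t$ is the same expectation for the pair $(A,\mathcal L_\varepsilon A)$. Hence
$$\limsup_t|\Psi_0^t-\Psi_M^t|\le CM^{-1/4}.$$
By (5.1) again, $\Psi_M^t$ converges to $E\phi(\mathcal L_1A(0)+\max(F_0-A))$. Let $M\to\infty$ and then $\beta\to0$. We obtain, for every $f$,
$$\mathcal Q_{0,1}A^t(0)+\max(f-A^t)\Longrightarrow\mathcal L_1A(0)+\max(f-A).$$
These limits determine the finite-dimensional distribution functions of $A^t-\mathcal Q_{0,1}A^t(0)$. Since $A^t(0)=0$, the proposition follows. ∎

### 6.2 Proof of Theorem 1.3

Let $f_k(y)=-k|y|$ on $[-1,1]$ and $f_k=-\infty$ elsewhere. Condition $A^t$ to stay within $\beta$ of $f_k$ on $[-1,1]$. This event has positive limiting probability, and its boundary is null for Brownian motion.

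On this event, the region $|y|>1$ contributes at most $-k+\beta+Z$ to $\mathcal Q_{0,1}A^t(0)$, up to $o(1)$. Here $Z$ is a tight variable depending only on the environment and on the increments outside $[-1,1]$. Its law is therefore unaffected by the conditioning. The same holds for $\mathcal L$.

Apply Proposition 6.2, and let $\beta\to0$ and $k\to\infty$. Since $\mathcal L_1f_k(0)\to\mathcal L(0,0;0,1)$,
$$\lim_{k\to\infty}\limsup_{t\to\infty}\ \operatorname{dist}\big(\mathcal Q_{0,1}f_k(0),\mathrm{TW}\big)=0,\tag{6.1}$$
where dist is the Lévy–Prokhorov distance on the compactified line.

Put
$$g_t(y)=H^{-1}\big(\log T(0,x+Ry)+\theta(x+Ry)-t\Lambda(\theta)\big).$$
We must show that $g_t(0)\Rightarrow\mathrm{TW}$. Splitting space into cells of length $1/\lambda$ gives
$$\mathcal Q_{0,1}f_k(0)\le\max_{|y|\le1}(g_t(y)-k|y|)+o(1).\tag{6.2}$$

Conversely, $\theta Ry\ge Hky$ for $y\ge0$ and large $t$. So the part of $T(0,x)$ coming from $[x,x+R]$ contributes at most $\mathcal Q_{0,1}f_k(0)$ to $g_t(0)$. The remaining part contributes at most $\mathcal Q_{0,1}A^t(0)-\theta R/(2H)$ w.o.p., and this tends to $-\infty$. Thus $g_t(0)\le\mathcal Q_{0,1}f_k(0)+o(1)$ whenever the right side stays bounded below.

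It remains to bound the right side of (6.2) by $g_t(0)$ plus a small error. By (2.1), we may vary the starting point instead of the endpoint. Let $B^\pm=K_{0,t}e^{\theta_\pm W}$, with $\theta_\pm=\theta\pm qH/R$.

The kernel $T$ is totally positive of order two, and $B^\pm(y)$ is the integral of $T(y,\cdot)$ against $de^{\theta_\pm W}$. Consequently, for $y\ge0$,
$$T(-y,x)\,\mu_t^{\theta_-}(X_t\le x)\le T(0,x)\,\frac{B^-(-y)}{B^-(0)},$$
$$\tfrac12\,T(y,x)\,\mu_t^{\theta_+}(X_t\ge x+R)\le T(0,x)\,\frac{B^+(y)}{B^+(0)}.$$
The second inequality holds when $\theta_+(W(x+R)-W(x))\ge\log2$, and hence w.o.p.

By Lemma 4.1 and Proposition 4.4, both polymer probabilities exceed $1/2$ with probability close to one when $q$ is large. By the proof of Lemma 6.1, the rescaled increments of $\log B^\pm-\theta_\pm y$ are tight and equicontinuous. So, with probability close to one,
$$g_t(y)\le g_t(0)+q|y|+\Omega_t(|y|)+o(1)\qquad(|y|\le1),$$
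where $\Omega_t$ is a tight family of moduli of continuity. Letting $k\to\infty$ in (6.1) and (6.2) proves that $g_t(0)\Rightarrow\mathrm{TW}$. ∎

### 6.3 Proofs of Theorem 1.1 and Corollary 1.2

We use the following consequence of [SSS, Theorem 2.10]. Suppose that environment laws have mean $1/2$ and that
$$e^{-1}q(1-q)\,\mathbb P(\omega\in dq)\Rightarrow\nu(dq)\qquad\text{as }e\to0.$$
Then the quenched law of $e(2S_n-n)$, with $n=\lfloor t/e^2\rfloor$, converges in distribution to $K_{0,t}(0,\cdot)$.

Such laws exist for every $\nu$, with $\gamma=4e|\nu|$. To construct them, push $\nu$ into $[\sqrt e,1-\sqrt e]$, multiply by $e/(q(1-q))$, and place the remaining mass at $0$ and $1$ so that the mean is $1/2$.

The limiting kernel almost surely has no atom at a prescribed point, so the tail probabilities also converge in law. The coordinates of Theorem 1.3 are $2|\nu|x$ and $16|\nu|^2t$. In these coordinates its denominator tends to $(x^4/(8|\nu|^2t^3))^{1/3}$ as $e\to0$.

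For fixed $t$, the lattice functions $I_t$ are convex, are 1-Lipschitz, and vanish at $0$. Choose a subsequence of $e\to0$ along which they converge locally uniformly. Their limit, in the original coordinates, defines $I_t$ for the Howitt–Warren flow.

Given a sequence $(t,x)$, choose $e$ along this subsequence so small that the lattice and continuum variables are within $1/t$ in law. Theorem 1.3 applies to the resulting sequence of environments, after increasing $C_0$ by one. The asymptotics of $I_t$ and of its slopes pass to the limit. This proves Theorem 1.1.

For the corollary, put $H=\frac12|\nu|^{-2/3}x^{4/3}/t$ and $x_u=x+uHt/x$. Since $I_t'(v)\sim v$,
$$tI_t(x_u/t)=\log n+uH(1+o(1)).$$
By Theorem 1.1, $H^{-1}\log\big(nK_{0,t}(0,[x_u,\infty))\big)$ converges in law to $\mathrm{TW}-u$. Given the flow, the particles are independent, and $H\to\infty$. Therefore
$$P\Big(\max_{i\le n}X_t^i<x_u\Big)=\mathbb E\big(1-K_{0,t}(0,[x_u,\infty))\big)^n\longrightarrow P(\mathrm{TW}\le u).\qquad∎$$
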